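# Sharp stability for Borell's inequality, uniformly in the correlation and the volumes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in Borell's two-set noise stability inequality controls the square of the distance to a pair of parallel half-spaces. We determine the best dimension-free constant, up to a universal factor, for every correlation and every pair of volumes. We also find the optimal dependence on the volume in the quantitative Gaussian isoperimetric inequality for the symmetric difference, and we prove Eldan's conjectured two-sided estimate for the noise stability deficit.

## 1. Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. Let $\varphi,\Phi$ be the standard normal density and distribution function, and put $\bar\Phi=1-\Phi$. For $0<\rho<1$ write $s=\sqrt{1-\rho^2}$, and let $X,Y$ be jointly Gaussian standard vectors with $\mathbb E X_iY_j=\rho\delta_{ij}$. Put
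$$T_\rho f(x)=\int f(\rho x+sy)\,d\gamma(y),\qquad K_\rho(a,b)=\mathbb P(X_1\le a,\ Y_1\le b).$$
The density of $(X_1,Y_1)$ is
$$p_\rho(a,b)=\frac{\varphi(a)}{s}\varphi\Big(\frac{b-\rho a}{s}\Big)=\frac1{2\pi s}\exp\Big(-\frac{(a+b)^2}{4(1+\rho)}-\frac{(a-b)^2}{4(1-\rho)}\Big).\tag{1.1}$$

Throughout, $A,B$ are Borel sets with $\gamma(A)=\Phi(a)$ and $\gamma(B)=\Phi(b)$, where $a,b\in\mathbb R$. Borell's inequality [B] states that
$$\delta_\rho(A,B):=K_\rho(a,b)-\mathbb P(X\in A,\ Y\in B)\ge0 .$$
For a unit vector $\theta$ define
$$H_a^\theta=\{x:a+\theta\cdot x\ge0\},\qquad d(A,\theta)=\frac{\gamma(A\triangle H^\theta_a)}{\varphi(a)} .$$
Let $H(A)=H_a^\theta$ with $\theta$ the direction of $\int_Ax\,d\gamma$ (any direction if this vector vanishes), and let
$$\eta_\rho(A)=\int(1_{H(A)}-1_A)\,T_\rho1_{H(A)}\,d\gamma .$$
The letters $c,C$ denote positive universal constants, and $\asymp$ means equality up to such constants. The constants $c_a,C_a$ may depend on $a$.

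### Previous results

**Two sets.** Mossel and Neeman [MN, Theorem 1.4] proved that $A$ and $B$ are within
$$C(\rho,a,b)\,\delta_\rho(A,B)^{\frac14\frac{(1-\rho)(1-\rho^2)}{1+3\rho}}$$
of parallel half-spaces, together with the analogous statement for functions. To my knowledge this is the best two-set bound in the literature.

**One set.** For $A=B$ of volume $1/2$ and $\rho$ near $1$, [MN, Theorem 1.5] gives the exponent $1/4-\epsilon$. With $\alpha=\gamma(A\triangle H(A))$, Eldan [E2] proved
$$\delta_\rho(A,A)\ge c_a\sqrt{1-\rho}\,\alpha^2/|\log\alpha|\qquad\text{when }\alpha<\exp(-1/\rho).$$
He conjectured that the logarithm can be removed. He also conjectured that $c_a(1-\rho)\eta_\rho(A)\le\delta_\rho(A,A)\le C_a\eta_\rho(A)$.

Heilman [H] removed the logarithm for fixed $\rho$. Assuming $|\int_Ax\,d\gamma|\ge z_0$, he bounded $\delta_\rho(A,A)$ below by a multiple of $\eta_\beta(A)$ for $\beta<\rho$, with a constant that is $O(z_0^2(1-\rho)^2)$. For volume $1/2$ he obtained $\delta_\rho(A,A)\ge10^{-9}z_0^2\rho^2(1-\rho^2)^2\eta_\rho(A)$. Jones [J] recently gave a compactness proof of qualitative stability.

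**Isoperimetry.** Let $A^r$ be the open $r$-neighbourhood of $A$, and let $\gamma^+(A)=\liminf_{r\downarrow0}(\gamma(A^r)-\gamma(A))/r$. Barchiesi, Brancolini and Julin [BBJ] proved
$$\gamma^+(A)-\varphi(a)\ge \frac{c\,\varphi(a)}{1+a^2}\min_\theta d(A,\theta)^2 .$$
They derived this from a barycentric estimate in which the factor $1+a^2$ is necessary.

### New results

**Theorem 1.** *For all $n$, all $0<\rho<1$ and all $A,B\subset\mathbb R^n$,*
$$\delta_\rho(A,B)\ \ge\ c\,\rho(1-\rho)\,p_\rho(a,b)\,\min_\theta\big(d(A,\theta)+d(B,\theta)\big)^2 .$$
*Conversely, for every $(\rho,a,b)$ there are $A,B\subset\mathbb R^2$ with*
$$0<\delta_\rho(A,B)\le C\rho(1-\rho)\,p_\rho(a,b)\,\min_\theta\min\{d(A,\theta),d(B,\theta)\}^2 .$$

For $A=B$, Theorem 1 reads
$$\delta_\rho(A,A)\ge c\,\rho\sqrt{1-\rho}\,\exp\Big(\frac{\rho a^2}{1+\rho}\Big)\min_\theta\gamma(A\triangle H_a^\theta)^2.$$
It also gives the optimal form of the functional theorem of [MN].

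**Corollary.** *Let $f,g:\mathbb R^n\to[0,1]$ have means $\Phi(a),\Phi(b)$, and let*
$$\delta=K_\rho(a,b)-\mathbb EK_\rho\big(\Phi^{-1}(f(X)),\Phi^{-1}(g(Y))\big).$$
*For $|v|\le1$ put $h_{a,v}(x)=\Phi\big((a+v\cdot x)/\sqrt{1-|v|^2}\big)$, read as $1_{H_a^v}$ when $|v|=1$. Then for some $v$,*
$$\frac{\|f-h_{a,v}\|_{L^1(\gamma)}}{\varphi(a)}+\frac{\|g-h_{b,v}\|_{L^1(\gamma)}}{\varphi(b)}\le C\Big(\frac{\delta}{\rho(1-\rho)p_\rho(a,b)}\Big)^{1/2}.$$

To see this, apply Theorem 1 to $\{(x,z):\Phi(z)\le f(x)\}$ and $\{(x,z):\Phi(z)\le g(x)\}$ in $\mathbb R^{n+1}$. Let $v$ be the projection of $\theta$ to $\mathbb R^n$, and integrate out $z$.

The main ingredient of Theorem 1 removes the factor $1+a^2$ from the isoperimetric bound.

**Theorem 2.** *For all $n$ and all $A\subset\mathbb R^n$,*
$$\gamma^+(A)-\varphi(a)\ge c\,\varphi(a)\min_\theta d(A,\theta)^2 .$$
*For every $a$ this is optimal up to the value of $c$.*

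Finally, we prove Eldan's two-sided conjecture for all volumes, with the conjectured dependence on $\rho$ and no smallness assumption.

**Theorem 3.** *For all $n$, all $0<\rho<1$ and all $A\subset\mathbb R^n$,*
$$c_a(1-\rho)\,\eta_\rho(A)\le\delta_\rho(A,A)\le2\eta_\rho(A).$$
*The order of the factor $1-\rho$ is optimal.*

The upper bound in Theorem 3 is due to Eldan.

### Method and sources

Theorem 2 uses Eldan's martingale [E2], conditioned to end in $A$. This is a Föllmer process, a tool used for stability questions in [ELS]. We select the direction of the half-space through a weak Poincaré inequality instead of the barycentre. That inequality is proved by the covariance method of stochastic localization [E1]; see also [DLSS].

To prove Theorem 1, we find a nearly isoperimetric level set of $T_\rho1_A$, in the spirit of the level-set arguments of [GGRT]. This shows that each of $A,B$ is close to some half-space. We align the two half-spaces by two-point symmetrization [BT] and by continuity along the monotone flow of [MN]. The latter device goes back to Christ [C].

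## 2. Preliminaries

We use the Gaussian isoperimetric inequality of Borell and Sudakov–Tsirelson:
$$\gamma(A^r)\ge\Phi(a+r)\qquad(r>0).\tag{2.1}$$

Write $\langle u\rangle=1+|u|$ and $\lambda(u)=\varphi(u)/\Phi(u)$. The following facts are standard. The function $\lambda$ is decreasing and $\lambda(u)\ge-u$. Moreover $\lambda(u)\asymp\langle u\rangle$ for $u\le0$, and $\lambda(u)\asymp\varphi(u)$ for $u\ge0$. We also have
$$\bar\Phi(u)\ge \frac{c\,\varphi(u)}{\langle u\rangle},\qquad d(A,\theta)\le \frac{C}{\langle a\rangle},\qquad \varphi(u+z)\asymp\varphi(u)\ \text{ for }|z|\le\frac1{\langle u\rangle}.\tag{2.2}$$

Plackett's identity states that $\partial_rK_r=p_r$ for $-1<r<1$. Hence, if $\theta,\theta'$ form an angle $\alpha$,
$$\gamma(H_a^\theta\triangle H_a^{\theta'})=\frac1\pi\int_0^\alpha\exp\Big(-\frac{a^2}2\big(1+\tan^2\tfrac t2\big)\Big)dt\ \asymp\ \varphi(a)\min\{\alpha,1/\langle a\rangle\}.\tag{2.3}$$

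**Lemma 4.** *Let $\gamma(E)=\Phi(u)$, $\xi=\varphi(u)^{-1}\int_Ex\,d\gamma$ and $\mu=\gamma(\cdot\mid E)$.*

*(i) For every unit vector $\theta$, $\;1-\theta\cdot\xi\ge d(E,\theta)^2/8$. In particular $|\xi|\le1$.*

*(ii) $\|\operatorname{Cov}\mu\|_{\rm op}\le C\big(1+\lambda(u)^2(1-|\xi|^2)\big)$.*

*Proof.* (i) Put $V(x)=u+\theta\cdot x$. Then
$$\varphi(u)(1-\theta\cdot\xi)=\int V(1_{H_u^\theta}-1_E)\,d\gamma=\int_{E\triangle H_u^\theta}|V|\,d\gamma.$$
On one side of $0$ the density of $V$ is at most $\varphi(u)$. That side carries half of the mass of $E\triangle H_u^\theta$. So the integral is at least $\big(\tfrac12\gamma(E\triangle H_u^\theta)\big)^2/(2\varphi(u))$.

(ii) If $u\ge-1$, then $\mu\le C\gamma$ and the claim follows. Suppose $u<-1$. Write $\lambda=\lambda(u)\ge|u|$ and $\xi=|\xi|\theta$, and put $g=1-|\xi|^2$. Since $\log\Phi$ is concave,
$$\gamma(V>r)=\Phi(u-r)\le\Phi(u)\exp(-\lambda r)\qquad\text{for all }r\in\mathbb R.$$
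Also $\mathbb E_\mu V=u+\lambda|\xi|\ge-\lambda g$.

Let $\zeta\perp\theta$ be a unit vector and let $Z=\lambda V+(\zeta\cdot x)^2/4$. Independence gives $\gamma(Z>r)\le\sqrt2\,\Phi(u)\exp(-r)$. Thus $\mathbb E_\mu Z\le\sqrt2$, and
$$\mathbb E_\mu(\zeta\cdot x)^2\le4\sqrt2+4\lambda^2g.$$

In the direction $\theta$, the tail bound gives $\mathbb E_\mu V_+\le1/\lambda$ and $\mathbb E_\mu V_+^2\le2$. Therefore $\mathbb E_\mu V_-\le1/\lambda+\lambda g$. Now
$$V_-^2\le3|u|V_-+3(\theta\cdot x)^21_{\{\theta\cdot x<-2|u|\}},$$
and the last term has $\gamma$-integral at most $C\Phi(u)$. Hence $\mathbb E_\mu V^2\le C+3\lambda^2g$. ∎

### The martingale

For $0\le t<1$ and $x\in\mathbb R^n$ define
$$A_{t,x}=\frac{A-x}{\sqrt{1-t}},\qquad M=\gamma(A_{t,x}),\qquad u=\Phi^{-1}(M),\qquad U=\sqrt{1-t}\,u,$$
$$\xi=\nabla_xU=\frac1{\varphi(u)}\int_{A_{t,x}}y\,d\gamma(y),\qquad e=1-|\xi|^2 .$$
These are smooth functions of $(t,x)$. By Lemma 4(i), $U(t,\cdot)$ is $1$-Lipschitz; this is the gradient bound of Bakry and Ledoux [BL].

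Let $W$ be a standard Brownian motion with filtration $(\mathcal F_t)$. A subscript $t$ on these functions means evaluation at $(t,W_t)$. Then $M_t=\mathbb P(W_1\in A\mid\mathcal F_t)$ and $U_0=a$. Itô's formula gives
$$dM_t=\frac{\varphi(u_t)}{\sqrt{1-t}}\,\xi_t\cdot dW_t,\qquad dU_t=\xi_t\cdot dW_t-\frac{u_te_t}{2\sqrt{1-t}}\,dt.\tag{2.4}$$
Since $(\varphi\circ\Phi^{-1})''=-1/(\varphi\circ\Phi^{-1})$, it also gives the equality in
$$\varphi(a)+\int_0^t\frac{\mathbb E[\varphi(u_r)e_r]}{2(1-r)^{3/2}}\,dr=\frac{\mathbb E\varphi(u_t)}{\sqrt{1-t}}\le\gamma^+(A).\tag{2.5}$$
For the inequality, apply (2.1) to $A_{t,W_t}$ to get
$$\gamma(A^r)-\gamma(A)\ge\mathbb E\big[\Phi(u_t+r/\sqrt{1-t})-\Phi(u_t)\big].$$
Then divide by $r$ and let $r\downarrow0$.

## 3. Proof of the inequality in Theorem 2

Write $\gamma^+(A)=(1+D)\varphi(a)$. We use this hypothesis only through the bound $\mathbb E\varphi(u_t)/\sqrt{1-t}\le(1+D)\varphi(a)$ from (2.5). That bound is unchanged when $A$ is replaced by its complement, so we may assume $a\le0$.

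Put $\ell=\langle a\rangle$ and $\varepsilon=\ell\sqrt D$. Let $Q=\mathbb P(\cdot\mid W_1\in A)$. **In this section $\mathbb E$ denotes expectation under $Q$.** Since $d(A,\theta)=2Q(W_1\notin H_a^\theta)/\lambda(a)$ and $\lambda(a)\asymp\ell$, it suffices to find $\theta$ with
$$Q(W_1\notin H_a^\theta)\le C\varepsilon.\tag{3.1}$$

Let $\Lambda_t=\lambda(u_t)/\sqrt{1-t}$. The density of $Q$ on $\mathcal F_t$ is $M_t/M_0$. By Girsanov's theorem,
$$dW_t=d\widetilde W_t+\Lambda_t\xi_t\,dt$$
for a $Q$-Brownian motion $\widetilde W$. The process $\Lambda_t\xi_t=(\nabla M)_t/M_t$ is a $Q$-martingale, because $(\nabla M)_t$ is a $\mathbb P$-martingale. Dividing (2.5) by $\Phi(a)$ gives
$$\Lambda_0\le\mathbb E\Lambda_t\le(1+D)\Lambda_0,\qquad\int_0^1\mathbb E[\Lambda_te_t]\,dt\le2D\Lambda_0.\tag{3.2}$$

### Step 1: the weights $\Lambda_t$ are comparable to $\ell$

Let $t_1\le1/100$ be a small universal constant, and put
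$$N=\sup_{t\le t_1}\Big|\int_0^t\xi_r\cdot d\widetilde W_r\Big|.$$
Then $Q(N>x)\le2\exp(-x^2/(2t_1))$. By (2.4), the drift of $U_t$ under $Q$ is at most $C\langle U_t\rangle$ in absolute value. Hence
$$\sup_{t\le t_1}|U_t-a|\le N+Ct_1\Big(\ell+\sup_{t\le t_1}|U_t-a|\Big).$$
Fix $t_1$ so small that this implies $|u_t-a|\le\ell/4+2N$ on $[0,t_1]$.

If $N\le\ell/8$, then $\lambda(u_t)\ge\lambda(1-\ell/2)\ge c\ell$. Otherwise $\lambda(u_t)\ge\varphi(1+2N)\ge c\ell\exp(-5N^2)$. So the random variable $R=C\exp(5N^2)\ge1$ satisfies
$$\ell/R\le\Lambda_t\le R\ell,\qquad\langle u_t\rangle\le R\ell\quad(t\le t_1),\qquad\mathbb ER^6\le C.\tag{3.3}$$

For a random scalar or vector $Z$ write
$$\|Z\|_*=\big(\mathbb E\min\{1,|Z|\}^{3/2}\big)^{2/3}.$$
This quantity is subadditive. Hölder's inequality and (3.3) give
$$\|Z\|_*\le C\big(\mathbb E[|Z|^2/R]\big)^{1/2}.\tag{3.4}$$
In particular, $I=\int_0^{t_1}\Lambda_t^2e_t\,dt$ satisfies $\mathbb E[I/R]\le C\varepsilon^2$ by (3.2) and (3.3). Therefore
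$$Q(I\ge1)\le\|\sqrt I\|_*^{3/2}\le C\varepsilon^{3/2}.\tag{3.5}$$

### Step 2: $\xi_t$ is almost constant along a path

For $t\le t_1$ put
$$q_t=1-\xi_t\cdot\xi_{t_1}=\tfrac12\big(e_t+e_{t_1}+|\xi_t-\xi_{t_1}|^2\big).$$
The martingale property and (3.2) give
$$\mathbb E[\Lambda_{t_1}q_t]=\mathbb E\Lambda_{t_1}-\mathbb E[\Lambda_t|\xi_t|^2]\le D\Lambda_0+\mathbb E[\Lambda_te_t].$$
By (3.2) and (3.3), it follows that $\int_0^{t_1}\mathbb E[\ell^2q_t/R]\,dt\le C\varepsilon^2$. Thus by (3.4), for some deterministic $t_0\le t_1/2$,
$$\Big\|\ell\Big(\int_0^{t_1}q_t\,dt\Big)^{1/2}\Big\|_*+\|\ell(\xi_{t_1}-\xi_{t_0})\|_*+\|\ell\sqrt{e_{t_1}}\|_*\le C\varepsilon.\tag{3.6}$$

### Step 3: $\xi_{t_1}$ is almost deterministic

We first prove a weak Poincaré inequality. If $\chi$ is a complex-valued function of $W_{t_1}$ with $|\chi|=1$, then
$$\operatorname{Var}\chi\le C\,\mathbb E\operatorname{Var}(\chi\mid\mathcal F_{t_0})+C\varepsilon^{3/2}.\tag{3.7}$$

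Write $\mathbb E[\chi\mid\mathcal F_t]=Z(t,W_t)$ and $v_t=\operatorname{Var}(\chi\mid\mathcal F_t)=1-|Z(t,W_t)|^2$. Given $W_t=x$, the density of $W_{t_1}$ at $y$ is proportional to $M(t_1,y)\exp\big(-|y-x|^2/(2(t_1-t))\big)$. Differentiating in $x$ gives
$$\nabla Z(t,W_t)=\frac{\operatorname{Cov}(\chi,W_{t_1}\mid\mathcal F_t)}{t_1-t}.$$

Given $\mathcal F_t$, the vector $(W_1-W_t)/\sqrt{1-t}$ has law $\gamma(\cdot\mid A_{t,W_t})$. Given also $W_1$, the path on $[t,1]$ is a Brownian bridge. So Lemma 4(ii) yields
$$\|\operatorname{Cov}(W_{t_1}\mid\mathcal F_t)\|_{\rm op}\le C(1+\Lambda_t^2e_t).$$
By Cauchy–Schwarz, $|\nabla Z(t,W_t)|^2\le k_tv_t$ for $t\le t_0$, where $k_t=C(1+\Lambda_t^2e_t)$.

The drift of $v_t$ is $-|\nabla Z|^2$, so $v_t\exp(\int_0^tk_r\,dr)$ is a local submartingale on $[0,t_0]$. Stop it at time $t_0$ or when $\int_0^t\Lambda_r^2e_r\,dr$ reaches $1$, whichever comes first. The stopped process is bounded, and we obtain $v_0\le C\,\mathbb Ev_{t_0}+C\,Q(I\ge1)$. By (3.5), this proves (3.7).

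Apply (3.7) to $\chi=\exp(i\ell\,\Theta\cdot\xi_{t_1})$ with $\Theta\in\mathbb R^n$. For an independent copy $\xi'$ of $\xi_{t_1}$, we get
$$\mathbb E\big|\chi-\exp(i\ell\,\Theta\cdot\xi')\big|^2\le C\,\mathbb E\big|\chi-\exp(i\ell\,\Theta\cdot\xi_{t_0})\big|^2+C\varepsilon^{3/2}.$$
Average over $\Theta$ with the isotropic stable law whose characteristic function is $\exp(-|x|^{3/2})$. Since $1-\exp(-|x|^{3/2})\asymp\min\{1,|x|\}^{3/2}$, the bound (3.6) gives $\|\ell(\xi_{t_1}-\xi')\|_*\le C\varepsilon$.

By the last term of (3.6), the same bound holds with $\xi'$ replaced by a nearest unit vector. By Fubini's theorem there is then a deterministic unit vector $\theta$ with
$$\|\ell(\xi_{t_1}-\theta)\|_*\le C\varepsilon.$$
Put $z_t=1-\theta\cdot\xi_t=\frac12(e_t+|\xi_t-\theta|^2)$. Then $z_t\le2q_t+|\xi_{t_1}-\theta|^2$. Using (3.6) again,
$$\|\Xi\|_*\le C\varepsilon,\qquad\text{where }\ \Xi=\ell\Big(z_{t_1}+\int_0^{t_1}z_t\,dt\Big)^{1/2}.\tag{3.8}$$

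### Step 4: locating the half-space

Let $J=U_{t_1}-a-\theta\cdot W_{t_1}$. By (2.4) and the identity $(\xi_t-\theta)\cdot\xi_t=z_t-e_t$,
$$\ell J=N'+\ell\int_0^{t_1}\Big(\Lambda_t(z_t-e_t)-\frac{u_te_t}{2\sqrt{1-t}}\Big)dt,\qquad N'=\ell\int_0^{t_1}(\xi_t-\theta)\cdot d\widetilde W_t.$$
Since $e_t\le2z_t$, the second term is at most $CR\,\Xi^2$ in absolute value.

The stochastic integral defining $N'$ has quadratic variation at most $2\Xi^2$. Stop it when the quadratic variation reaches $2$, and apply the Burkholder–Davis–Gundy inequality. This gives
$$\|N'\|_*^{3/2}\le Q(\Xi\ge1)+C\|\Xi\|_*^{3/2}\le C\varepsilon^{3/2}.$$

Now $W_1\in H_a^\theta$ if and only if $(W_1-W_{t_1})/\sqrt{1-t_1}\in H^\theta_{u'}$, where $u'=u_{t_1}-J/\sqrt{1-t_1}$. By Lemma 4(i),
$$Q(W_1\notin H_a^\theta\mid\mathcal F_{t_1})\le\lambda(u_{t_1})\sqrt{2z_{t_1}}+\Big(1-\frac{\Phi(u')}{\Phi(u_{t_1})}\Big)_+ .$$
If $\ell|J|\le1$, the last term is at most $2|J|\lambda(u_{t_1}-2)\le CR\ell|J|$. The left side never exceeds $1$. So in all cases it is at most
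$$CR\big(\min\{1,\Xi\}+\min\{1,\ell|J|\}\big)\le CR^2\big(\min\{1,\Xi\}+\min\{1,|N'|\}\big).$$
Hölder's inequality with exponents $3$ and $3/2$ now gives (3.1). ∎

## 4. Each set is close to a half-space

In this section and the next, write $p=p_\rho(a,b)$, and let $\Delta>0$ be any number with
$$\delta_\rho(A,B)\le\Delta\,\rho s^2p.\tag{4.1}$$

**Proposition 5.** *There is a universal $C_*$ such that (4.1) implies*
$$\min_\theta d(A,\theta)\le C_*\sqrt\Delta\quad\text{and}\quad\min_\theta d(B,\theta)\le C_*\sqrt\Delta.$$

*Proof.* By symmetry it suffices to treat $B$. By (2.2), we may assume $\sqrt\Delta\,\langle b\rangle\le c_0$. The small universal constant $c_0$ is chosen last, and the other constants in Steps 1–5 do not depend on it.

Complementing both sets preserves (4.1), so we may also assume $L:=b-\rho a\ge0$. Put
$$m=L+s,\qquad z_0=\min\{m,1/\langle b\rangle\},\qquad\kappa=\min\{\Delta m,\sqrt\Delta\}.$$
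Note that $\Delta s\le\kappa\le c_0z_0$.

**Step 1: splitting the deficit.** Let $\Psi(y)=\Phi((a-\rho y)/s)$, a decreasing function. Then
$$f:=T_\rho1_A=\Psi\circ F,\qquad F(x)=\frac{a-U(\rho^2,\rho x)}{\rho},$$
and $F$ is $1$-Lipschitz. Let
$$G(y)=\min\{t:\gamma(F\le t)\ge\Phi(y)\}.$$
The function $G$ is nondecreasing and pushes the standard normal law to the law of $F$. By (2.1), $G(y+r)\le G(y)+r$ for $r>0$. So $\omega(y)=y-G(y)$ is Lipschitz and nondecreasing.

Since $\int f\,d\gamma=\Phi(a)=\int\Psi\varphi$, we may define
$$\delta_1:=\int_{-\infty}^b\big[\Psi(y)-\Psi(y-\omega(y))\big]\varphi(y)\,dy=\int_b^\infty\big[\Psi(y-\omega(y))-\Psi(y)\big]\varphi(y)\,dy.\tag{4.2}$$
The first integral is nonnegative if $\omega(b)\le0$, and the second is nonnegative if $\omega(b)\ge0$. Hence $\delta_1\ge0$.

With $\tau=\Psi(G(b))$, we have
$$\delta_\rho(A,B)-\delta_1=\int(f-\tau)_+\,d\gamma-\int_B(f-\tau)\,d\gamma\ge\int_{B^c}(f-\tau)_+\,d\gamma.\tag{4.3}$$

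We record two computations. The first is
$$\varphi(y)\,\partial_t\Psi(y-t)=\rho\,p_\rho(a+\rho t,y).\tag{4.4}$$
The second is that, for $0\le t\le z_0$,
$$\log\frac{p_\rho(a+\rho t,b)}{p}=\frac{tL}{s^2}-tb-\frac{\rho^2t^2}{2s^2}\ge\frac{tm}{2s^2}-\frac ts-1\ge\frac{tm}{4s^2}-2.\tag{4.5}$$
The last inequality uses $t/s\le1+t^2/(4s^2)$ and $t\le m$.

**Step 2: $\omega(b)\le C_1\kappa$.** Suppose $\omega(b)>0$, and let $z=\min\{\omega(b),z_0\}$. For $0\le t\le z$ we have $|L-\rho^2t|\le m$. So (2.2) and (4.5) give
$$\int_b^\infty p_\rho(a+\rho t,y)\,dy=\varphi(a+\rho t)\,\bar\Phi\Big(\frac{L-\rho^2t}{s}\Big)\ge \frac{cs^2}{m}\,p_\rho(a+\rho t,b)\ge cs^2p\Big(\frac1m+t\Big).$$
Use the second integral in (4.2), the monotonicity of $\omega$, and (4.4). They give
$$\Delta\rho s^2p\ge\delta_1\ge c\rho s^2p\,(z/m+z^2).$$
Thus $z\le C_1\kappa$. For small $c_0$ this is less than $z_0$, so $z=\omega(b)$.

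**Step 3: $\omega(b')\ge-C\kappa$, where $b'=b-m/2$.** Suppose $\omega(b')<0$, and let $z=\min\{-\omega(b'),z_0/200\}$. We may assume $C_1\kappa\le z_0/200$.

We have $\omega\le-z$ on $(-\infty,b']$ and $\omega\le C_1\kappa$ on $[b',b]$. So the first integral in (4.2) gives
$$\frac{\delta_1}\rho\ge\int_{-z}^0\!\int_{-\infty}^{b'}p_\rho(a+\rho t,y)\,dy\,dt-\int_0^{C_1\kappa}\!\!\int_{b'}^\infty p_\rho(a+\rho t,y)\,dy\,dt.\tag{4.6}$$
Put $\nu=m^2/s^2$. For $|t|\le z_0/200$, the bound $|\rho a|\le|b|+m$ gives
$$\Big|\log\frac{\varphi(a+\rho t)}{\varphi(a)}\Big|\le1+\frac\nu{200}.$$
For the same $t$,
$$\frac{b'-\rho(a+\rho t)}{s}\ge\frac{m}{4s}-1,\qquad\text{and}\qquad\bar\Phi\Big(\frac m{4s}-1\Big)\le C\exp(-\nu/64).$$
Hence the first inner integral in (4.6) is at least $c\varphi(a)\exp(-\nu/200)$, and the second is at most $C\varphi(a)\exp(\nu/200-\nu/64)$. Also,
$$\delta_1/\rho\le\Delta s\,\varphi(a)\varphi(m/s-1)\le C\kappa\,\varphi(a)\exp(-\nu/64).$$
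Therefore $z\le C\kappa\exp(\nu/100-\nu/64)\le C\kappa$. For small $c_0$ this is less than $z_0/200$, so $z=-\omega(b')$.

Steps 2 and 3 show that, for a universal $C_2\ge1$,
$$|\omega|\le C_2\kappa\quad\text{on }[b-m/2,\,b].\tag{4.7}$$

**Step 4: a nearly isoperimetric level set.** Let $w=\min\{m/2,\ c_1/\sqrt\Delta\}$, where $c_1\le1/2$ is a small constant fixed below. Then $\kappa/w\le\Delta/c_1$. By (4.7), there is a point $y\in(b-w,b-w/2)$ at which $\omega$ is differentiable and
$$\omega'(y)\le4C_2\Delta/c_1.$$
For small $c_0$ this is at most $1/2$, so $G'(y)\ge1/2$. In particular, the set $E=\{F\le G(y)\}$ has measure exactly $\Phi(y)$.

For $h>0$ and $r=G(y+h)-G(y)$, we have
$$\gamma(E^r)\le\gamma(F<G(y+h))\le\Phi(y+h).$$
Hence $\gamma^+(E)\le\varphi(y)/G'(y)$. Theorem 2 gives $\theta$ with $d(E,\theta)\le C\sqrt{\Delta/c_1}$, where $C$ does not depend on $c_1$.

If $c_0\le c_1$, then $\langle y\rangle\sqrt{\Delta/c_1}\le2\sqrt{c_1}$. Fix $c_1$ small enough to apply the last estimate in (2.2) at $y$. It yields
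$$\gamma(E\cap H_y^\theta)\ge\Phi(y-C\sqrt\Delta).\tag{4.8}$$

**Step 5: from $E$ to $B$.** Let $\zeta=\min\{4C_2\sqrt\Delta,\ m/4\}$. For small $c_0$,
$$4C_2\kappa\le\zeta\le\min\{w/2,z_0\}.$$
Put $r=b-y-\zeta>0$ and $E'=(E\cap H_y^\theta)^r$. Then $E'\subset H_b^\theta$. By (2.1), (4.8) and (2.2),
$$\gamma(H_b^\theta\setminus E')\le\Phi(b)-\Phi(b-C\sqrt\Delta)\le C\sqrt\Delta\,\varphi(b).$$

By (4.7), on $E'$ we have $F\le G(y)+r\le b-3\zeta/4$, while $G(b)\ge b-\zeta/4$. So (4.4) and (4.5) give
$$f-\tau\ge\Psi(b-3\zeta/4)-\Psi(b-\zeta/4)\ge c\rho\zeta p/\varphi(b)\qquad\text{on }E'.$$
By (4.3), and since $\zeta\ge\min\{\sqrt\Delta,s/4\}$,
$$\gamma(E'\setminus B)\le C\Delta s^2\varphi(b)/\zeta\le C\sqrt\Delta\,\varphi(b).$$
Thus $\gamma(B\triangle H_b^\theta)=2\gamma(H_b^\theta\setminus B)\le C\sqrt\Delta\,\varphi(b)$. ∎

## 5. Aligning the half-spaces

Put $\sigma=1/(1+|a|+|b|)$.

**Lemma 6.** *Assume (4.1). Suppose that $d(A,\theta)\le C_*\sqrt\Delta$, that $d(B,\theta')\le C_*\sqrt\Delta$, and that the angle between $\theta$ and $\theta'$ is at most $\sigma$. Then this angle is at most $C_3\sqrt\Delta$, with $C_3$ universal.*

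*Proof.* By symmetry assume $a\le b$. Let the angle be $2\psi>0$, and choose coordinates so that
$$H_a^\theta=\{x_1\cos\psi-x_2\sin\psi\le a\},\qquad H_b^{\theta'}=\{x_1\cos\psi+x_2\sin\psi\le b\}.$$
Let $\bar x$ be the reflection of $x$ in $\{x_2=0\}$, and let $k$ be the density of $(X,Y)$. Put
$$f_\pm(x)=1_A(x)\pm1_A(\bar x),\quad g_\pm(y)=1_B(y)\pm1_B(\bar y),\quad k_\pm=k(x,y)\pm k(x,\bar y).$$
Then
$$\mathbb P(X\in A,Y\in B)=\frac12\iint_{x_2,y_2>0}(f_+g_+k_++f_-g_-k_-)\,dx\,dy,$$
and $k_-=\big(1-\exp(-2\rho x_2y_2/s^2)\big)k\ge0$ on this domain.

Now polarize both sets: whenever a set contains exactly one of $x,\bar x$, replace that point by the one with $x_2>0$. This preserves the volumes and $f_+,g_+$, and it replaces $f_-,g_-$ by their absolute values. Borell's inequality for the polarized sets therefore gives
$$\delta_\rho(A,B)\ge\frac\rho2\,\mathbb P\big((X,Y)\in\mathcal G\big),\tag{5.1}$$
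where
$$\mathcal G=\{(x,y):x_2,y_2\ge1,\ x\in A,\ \bar x\notin A,\ y\notin B,\ \bar y\in B\}.$$

Define a probability measure $\Pi$ on pairs $(x,y)$ as follows. Let $(x_1,y_1)=(a+z,\ b+z-t)$, with $z$ and $t$ independent and uniform on $[0,\psi/2]$ and $[0,s\psi/2]$ respectively. Independently, give the remaining coordinates the law of $(X_i,Y_i)_{i\ge2}$ conditioned on $X_2,Y_2\in[1,2]$. This event has probability at least $(\Phi(2)-\Phi(1))^2$, by the Hermite expansion. The measure $\Pi$ has three properties.

1. The law of $(X,Y)$ is at least $cps\psi^2\,\Pi$. Indeed, on the support of $\Pi$ we have $(y_1-x_1)^2\le(b-a)^2+s^2\psi^2$ and $|x_1+y_1-a-b|\le\psi\le\sigma$. So $p_\rho(x_1,y_1)\ge cp$ by (1.1).
2. The marginals of $\Pi$ are at most $C\gamma/(\psi\varphi(a))$ and $C\gamma/(\psi\varphi(b))$, by (2.2).
3. On the support of $\Pi$, we have $|x_1\cos\psi-a|\le3\psi/4<x_2\sin\psi$. So $x\in H_a^\theta$ and $\bar x\notin H_a^\theta$. Likewise $y\notin H_b^{\theta'}$ and $\bar y\in H_b^{\theta'}$.

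By properties 2 and 3,
$$\Pi(\mathcal G^c)\le C\big(d(A,\theta)+d(B,\theta')\big)/\psi\le C\sqrt\Delta/\psi.$$
So either $\psi\le C\sqrt\Delta$, or $\Pi(\mathcal G)\ge1/2$. In the second case, (5.1) and property 1 give $\Delta\rho s^2p\ge c\rho ps\psi^2$. Again $\psi\le C\sqrt\Delta$. ∎

**Proof of the lower bound in Theorem 1.** Since $s^2\asymp1-\rho$, it suffices to show that (4.1) implies $d(A,\theta)+d(B,\theta)\le C\sqrt\Delta$ for some $\theta$. Let $c_2$ be a small universal constant.

First suppose $\sqrt\Delta\ge c_2\sigma$, and say $|a|\ge|b|$. By (2.2), $d(A,\theta)\le C\sqrt\Delta$ for every $\theta$. So the direction that Proposition 5 provides for $B$ works for both sets.

Now suppose $\sqrt\Delta<c_2\sigma$. For $t\in[0,1]$ let
$$A(t)=\{(x,z)\in\mathbb R^{n+1}:\Phi(z)\le T_t1_A(x)\},$$
and define $B(t)$ in the same way. These sets have the same volumes as $A$ and $B$, and their indicators depend continuously on $t$ in $L^1$. At $t=0$ they are parallel half-spaces. At $t=1$ they are $A\times\mathbb R$ and $B\times\mathbb R$.

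Every pair $(A(t),B(t))$ satisfies (4.1). To see this for $t<1$, let $(X',Y')$ be an independent copy of $(X,Y)$. Then $t(X,Y)+\sqrt{1-t^2}\,(X',Y')$ has the law of $(X,Y)$. Borell's inequality in $(X',Y')$ gives
$$\mathbb P(X\in A,Y\in B)\le\mathbb EK_\rho\big(\Phi^{-1}(T_t1_A(X)),\Phi^{-1}(T_t1_B(Y))\big).$$
This says exactly that $\delta_\rho(A(t),B(t))\le\delta_\rho(A,B)$.

Choose $0=r_0<\dots<r_N=1$ such that
$$\gamma(A(r_j)\triangle A(r_{j+1}))\le\sqrt\Delta\,\varphi(a),\qquad\gamma(B(r_j)\triangle B(r_{j+1}))\le\sqrt\Delta\,\varphi(b).$$
Let $\theta_j,\theta_j'$ be directions as in Proposition 5 for $A(r_j),B(r_j)$. We may take $\theta_0=\theta_0'$ and $\theta_N,\theta_N'\in\mathbb R^n$.

By (2.3) and the smallness of $c_2$, the angles $\angle(\theta_j,\theta_{j+1})$ and $\angle(\theta_j',\theta_{j+1}')$ are at most $C\sqrt\Delta$. So if $\angle(\theta_j,\theta_j')\le C_3\sqrt\Delta$, then
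$$\angle(\theta_{j+1},\theta_{j+1}')\le(C_3+2C)\sqrt\Delta\le\sigma,$$
and Lemma 6 improves this bound to $C_3\sqrt\Delta$. By induction, $\angle(\theta_N,\theta_N')\le C_3\sqrt\Delta$. Finally, (2.3) gives $d(B,\theta_N)\le d(B,\theta_N')+C\sqrt\Delta$, so $\theta=\theta_N$ works. ∎

## 6. Proof of the inequalities in Theorem 3

Write $\delta_\rho=\delta_\rho(A,A)$ and $\eta_\rho=\eta_\rho(A)$. Rotate so that $H=H(A)=\{x_1\le a\}$, and put $h=1_H-1_A$. With inner products and norms taken with respect to $\gamma$,
$$\delta_\rho=2\eta_\rho-\langle h,T_\rho h\rangle.\tag{6.1}$$
This gives the upper bound.

Let $q=|\int_Ax\,d\gamma|$, and define
$$N=\int|h|\min\{1,|x_1-a|\}\,d\gamma,\qquad\beta=\int|h|\,|x_1-a|\,d\gamma=\varphi(a)-q.$$
The function $h$ has mean zero. By the choice of $H$, its Hermite component of degree one has norm $\beta$.

With $\Psi$ as in Section 4,
$$\eta_\rho=\int|h|\,|\Psi(x_1)-\Psi(a)|\,d\gamma.$$
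Since $|a-\rho a|/s\le|a|$, the factor $|\Psi(x_1)-\Psi(a)|$ is comparable to $\min\{1,\rho|x_1-a|/s\}$, with constants depending only on $a$. Hence
$$c_a\rho N\le\eta_\rho\le C_a\min\{N,\rho\beta\}/s.\tag{6.2}$$

**Small correlations.** Borell's inequality at correlation $1/2$, combined with (6.1) and (6.2), gives
$$\langle h,T_{1/2}h\rangle\le2\eta_{1/2}\le C_aN.$$
Two applications of Cauchy–Schwarz give
$$\beta^2\le N\int|h|\big(|x_1-a|+|x_1-a|^2\big)\,d\gamma\le C_aN\|h\|_1^{1/2}.$$
The operator $T_\rho$ acts by $\rho^k$ on Hermite degree $k$. So for $\rho\le1/2$,
$$\langle h,T_\rho h\rangle\le\rho\beta^2+4\rho^2\langle h,T_{1/2}h\rangle\le C_a\big(\|h\|_1^{1/2}+\rho\big)\eta_\rho.$$
By (6.1), there is $\epsilon_a>0$ such that $\delta_\rho\ge\eta_\rho$ whenever $\rho\le\epsilon_a$ and $\|h\|_1\le\epsilon_a$.

If instead $\|h\|_1>\epsilon_a$, then $\beta\ge c_a$ by Lemma 4(i). For $\rho$ small in terms of $a$, the Hermite expansions of $1_H$ and $1_A$ give
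$$\delta_\rho\ge\rho\big(\varphi(a)^2-q^2\big)-\rho^2\ge\rho\varphi(a)\beta/2\ge c_a\eta_\rho.$$
Thus there is $\rho_0=\rho_0(a)>0$ such that, in both cases,
$$\delta_\rho\ge c_a\eta_\rho\qquad(0<\rho\le\rho_0).\tag{6.3}$$

**Large correlations.** Define $\Gamma(\Phi(u),r)=K_r(u,u)$. Its derivative in the first variable is $\partial_1\Gamma=2\Phi\big(u\sqrt{(1-r)/(1+r)}\big)$. Therefore
$$\tfrac12\varphi(u)^2\,\partial_1^2\Gamma=(1-r)p_r(u,u),\qquad\partial_r\Gamma=p_r(u,u).$$
For $0\le t\le\rho$ let $r=r(t)=(\rho-t)/(1-t)$, so that $r'=-(1-r)/(1-t)$. By (2.4), the process $\Gamma(M_t,r(t))$ has drift
$$-\frac{(1-r)\,p_r(u_t,u_t)\,e_t}{1-t}.$$
It starts at $K_\rho(a,a)$. It ends at $M_\rho^2$, whose mean is $\mathbb P(X\in A,Y\in A)$. Taking expectations under $\mathbb P$,
$$\frac{\delta_\rho}{\sqrt{1-\rho}}=\frac1{2\pi}\int_0^\rho\mathbb E\bigg[\frac{e_t}{\sqrt{1+r}}\exp\Big(-\frac{u_t^2}{1+r}\Big)\bigg]\frac{dt}{(1-t)^{3/2}}.$$

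The integrand is nonnegative. The exponential factor increases with $\rho$, and $1\le1+r\le2$. So for $\rho\ge\rho_0$, using (6.3) and (6.2),
$$\delta_\rho\ge\sqrt{\frac{1-\rho}2}\;\delta_{\rho_0}\ge c_a\sqrt{1-\rho}\,N\ge c_a(1-\rho)\,\eta_\rho.$$
Together with (6.3), this proves the lower bound. ∎

## 7. Sharpness

Fix $\rho,a,b$, and let $v(x)=x^2-1$. In $\mathbb R^2$ take
$$A_\epsilon=\{x_1\le a_\epsilon+\epsilon v(x_2)\},\qquad B_\epsilon=\{x_1\le b_\epsilon+\epsilon v(x_2)\},$$
where $a_\epsilon=a+O(\epsilon^2)$ and $b_\epsilon=b+O(\epsilon^2)$ keep the volumes equal to $\Phi(a)$ and $\Phi(b)$. We let $\epsilon\downarrow0$.

**Distance.** For $\theta_0=(-1,0)$ we have $d(A_\epsilon,\theta_0)=(\mathbb E|v(X_2)|+o(1))\epsilon$. Let $\theta_\epsilon$ minimize $d(A_\epsilon,\cdot)$, and let $\alpha$ be its angle with $\theta_0$. By (2.3), $\alpha\to0$.

The mirror image of $\theta_\epsilon$ under $x_2\mapsto-x_2$ is also a minimizer, and it makes an angle $2\alpha$ with $\theta_\epsilon$. So (2.3) gives $\alpha\le Cd(A_\epsilon,\theta_\epsilon)$, and then $d(A_\epsilon,\theta_0)\le Cd(A_\epsilon,\theta_\epsilon)$. Hence
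$$\min_\theta d(A_\epsilon,\theta)\ge c\epsilon$$
for small $\epsilon$, with $c$ universal. The same holds for $B_\epsilon$.

**Theorem 1.** Let $\widetilde K(x,y)=K_\rho(x,y)-\lambda_1\Phi(x)-\lambda_2\Phi(y)$, with $\lambda_1,\lambda_2$ chosen so that $\nabla\widetilde K(a,b)=0$. At $(a,b)$ we then have
$$\widetilde K_{xx}=\widetilde K_{yy}=-\rho\,p_\rho(a,b),\qquad\widetilde K_{xy}=p_\rho(a,b).$$
Also $\mathbb Ev(X_2)^2=2$ and $\mathbb Ev(X_2)v(Y_2)=2\rho^2$. Taylor's formula gives
$$\delta_\rho(A_\epsilon,B_\epsilon)=\widetilde K(a,b)-\mathbb E\widetilde K\big(a_\epsilon+\epsilon v(X_2),\,b_\epsilon+\epsilon v(Y_2)\big)=(2+o(1))\,\rho(1-\rho)\,p_\rho(a,b)\,\epsilon^2.$$
This proves the converse in Theorem 1.

**Theorem 2.** A second-order expansion gives
$$\gamma^+(A_\epsilon)=\mathbb E\Big[\varphi\big(a_\epsilon+\epsilon v(X_2)\big)\sqrt{1+4\epsilon^2X_2^2}\Big]=\varphi(a)\big(1+\epsilon^2+o(\epsilon^2)\big).$$
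So Theorem 2 is optimal for every $a$.

**Theorem 3.** For small $\epsilon$ we have $H(A_\epsilon)=\{x_1\le a\}$. The expansion of $\widetilde K$ with only one set perturbed gives
$$\eta_\rho(A_\epsilon)=\delta_\rho(A_\epsilon,H(A_\epsilon))=(1+o(1))\,\rho\,p_\rho(a,a)\,\epsilon^2.$$
Thus $\delta_\rho(A_\epsilon,A_\epsilon)/\eta_\rho(A_\epsilon)\to2(1-\rho)$. ∎
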